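\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\eop}{\hfill$\sharp$\medskip}

\title{Statistically Self-Similar Solutions of the Mullins--Sekerka Flow
via Forward-Backward Integral Equations and Screening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the three-dimensional Mullins--Sekerka flow has exact scaling
states at every sufficiently small positive volume fraction. These are random
solutions on $\R^3\times(0,\infty)$ that are mixing in space and whose law is
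invariant under rigid motions and the scaling $x\sim t^{1/3}$. We obtain them
from a system of integral equations in which the volume of each droplet is
integrated backward from its extinction time, while its centre and shape are
integrated forward. The extinction times are adjusted so that the screened
diffusion field becomes the fixed point of a contraction. This settles the
existence part of the dynamic scaling hypothesis for dilute Ostwald ripening,
for the full free boundary problem and without a mean field limit. The size
distributions of our states approximate the self-similar
Lifshitz--Slyozov--Wagner profiles, including the classical one. In particular,
the volume fraction does not determine the scaling state.
\end{abstract}

\section{Introduction}

A mixture of two phases keeps coarsening long after the phases have separated.
The patterns are complicated, but they are believed to be simple in a
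statistical sense: when lengths are measured in units of $t^{1/3}$, the pattern
should look the same at all late times. This is the hypothesis of statistical
self-similarity, or dynamic scaling; see Mullins \cite{mullins}, Mullins and
Vi\~nals \cite{mv} and Bray \cite{bray}. It asserts that the equation of motion
has a scale invariant random state, and that typical solutions approach such a
state. The state is a fixed point of the rescaled dynamics, so its existence is
the first thing to decide. Lifshitz and Slyozov \cite{ls} and Wagner
\cite{wagner} (LSW) found self-similar size distributions for a mean field
model, which describes the limit of zero volume fraction. At positive volume
fraction there are formal theories; see Marqusee and Ross \cite{mr} and
Voorhees \cite{voorhees}. The mean field model was derived rigorously, on
bounded time intervals and for spherical particles, by Niethammer \cite{n} and
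by Niethammer and Otto \cite{no}, who included screening. Alikakos and Fusco
\cite{af} treated finitely many nearly spherical particles. Niethammer and Pego
\cite{np} studied the large time behaviour of the mean field model. For the
full dynamics, Kohn and Otto \cite{ko} and Conti, Niethammer and Otto
\cite{cno} proved time-averaged upper bounds on the coarsening rate. More is
known for one-dimensional particle models. Lazar and Pemantle \cite{lp} found
one for which the Poisson process is invariant up to scale, and Eichenberg
\cite{eich} constructed coarsening solutions of a lattice model by working
backward in time. To our knowledge, no scaling state has been constructed for
the Mullins--Sekerka flow at any positive volume fraction.

In this paper we consider the two-phase Mullins--Sekerka flow of an open set
$\Omega(t)\subset\R^3$ with boundary $\Gamma(t)$ and indicator function $\chi$:
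\begin{equation}\label{MS}
\partial_t\chi=\Delta u\quad\text{in }\R^3\times(0,\infty),\qquad
u=H\quad\text{on }\Gamma(t).
\end{equation}
Here $H$ is the average of the principal curvatures, equal to $1/r$ on a ball
of radius $r$. The first equation says that $u$ is harmonic off $\Gamma(t)$ and
that the outward normal velocity $v$ is the jump of the normal derivative of
$u$. By a \emph{droplet} we mean a family of bounded open sets $\Omega_j(t)$,
$0<t<T_j$, that shrinks to a point as $t\uparrow T_j$ and whose boundaries
$\Gamma_j(t)$ are embedded spheres, with a parametrization that is locally
Lipschitz in $t$ with values in $C^2$.

\begin{defi}
A droplet solution is a union $\Omega(t)$ of droplets with disjoint closures,
locally finite in $\R^3\times(0,\infty)$, for which there is a function $u$ with
the following properties. We have $\partial_t\chi=\Delta u$ in distributions.
For almost every $t$, the function $u(\cdot,t)$ is continuous, equals $H$ on
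$\Gamma(t)$, and satisfies $\sup_x\int_{B(x,t^{1/3})}|u|\le Ct^{2/3}$.
\end{defi}

The last bound excludes fields that grow at spatial infinity. Equation
(\ref{MS}) is invariant under
\begin{equation}\label{group}
\Omega(t)\longmapsto a+\lambda O\,\Omega(t/\lambda^3),\qquad
a\in\R^3,\quad O\in O(3),\quad\lambda>0 .
\end{equation}

\begin{defi}
A scaling state of volume fraction $\phi\in(0,1)$ is a random droplet solution
with $\mathbb E\chi=\phi$ whose law is invariant under all the maps
(\ref{group}) and is mixing under translations. Its size distribution is the
limit, as $L\to\infty$, of the empirical distribution of the scaled radii
$t^{-1/3}(3|\Omega_j(t)|/4\pi)^{1/3}$ of the droplets in $B(0,L)$.
\end{defi}

Mixing gives the definition its physical meaning. It makes spatial averages in
a single sample obey the scaling laws exactly. It also excludes laws obtained
by averaging a periodic pattern over shifts, rotations and dilations.

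To explain the question, recall the LSW model. A ball of radius $r$ in the
uniform ambient field $ct^{-1/3}$ satisfies $r^2\,dr/dt=ct^{-1/3}r-1$. If it
vanishes at time $e^\theta$, then $r=t^{1/3}R(\theta-\log t)$, where
\begin{equation}\label{U}
R=(3U)^{1/3},\qquad U'=1+U-cR\ \text{ on }(0,\infty),\qquad U=0\ \text{ on }(-\infty,0].
\end{equation}
The function $U$ is bounded exactly when $c\ge c_*=(3/2)^{2/3}$. If the
parameters $\theta$ have density proportional to $e^{-\theta}$, the total volume
is constant in time. The scaled radii then have at all times the law $\nu_c$ of
$R(\sigma)$, where $\sigma$ is a standard exponential variable. These laws are
the self-similar LSW profiles, and $\nu_{c_*}$ is the classical one. Do they
survive when the droplets occupy a positive fraction of space, so that they
interact, drift and deform?

We show that they do. For every $c>c_*$ and every sufficiently small $\phi>0$
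there is a scaling state of volume fraction $\phi$ whose size distribution is
close to $\nu_c$ (Theorem \ref{main}). The classical profile is a limit of such
distributions (Theorem \ref{last}).

The question is not a small perturbation of an initial value problem. The
Coulomb interaction of the droplets is not summable, and the scaled volume of a
long-lived droplet is unstable forward in time. We therefore integrate the
volumes backward, and the centres and shapes forward. This splitting is the
Lyapunov--Perron method. Feng and Zhao \cite{fz} use it to construct
non-adapted stationary solutions of non-dissipative stochastic PDEs. Here there
is a further obstacle: conservation of mass prevents us from prescribing the
extinction times freely. We take approximate extinction times from a scale
invariant point process and correct them by a linear functional of the field.
The correction cancels the dependence of the local mass on the future of the
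field. What remains is the screened Laplacian, which is invertible.

Our result concerns existence at small volume fraction. The droplets we
construct never collide, and we do not claim that our states attract typical
initial data.

\section{Forward-backward integral equations for the droplets and the field}

Throughout, $c>c_*$ is fixed. For a large number $K$ we put
$$s=\log t,\qquad y=x/K,\qquad \ell=Kt^{1/3},\qquad\kappa=K^{-1/2}.$$
A dot denotes $\partial_s$, and $\delta g=g-\tilde g$ denotes the difference of
two versions of a quantity. Fix a smooth radial function $\zeta$, compactly
supported in $B(0,1)$ and equal to $1$ on $B(0,1/2)$. Set
$G_\ell(x)=\zeta(x/\ell)/(4\pi|x|)$. Then
$$\Delta(G_\ell*g)=\psi_\ell*g-g,\qquad\psi_\ell(x)=\ell^{-3}\psi(x/\ell),$$
where $\psi\in C_c^\infty(B(0,1))$ is radial and $\int\psi=1$.

Our main unknown is a function $p(y,s)$, which determines the ambient field
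\begin{equation}\label{f}
f(x,t)=t^{-1/3}\bigl(c+w(y,s)\bigr),\qquad w=\dot p+\tfrac23p .
\end{equation}
The first theorem reduces (\ref{MS}) to one equation for each droplet and one
equation for $p$.

\begin{thm}\label{reduce}
Let $K\ge12$, and let $p,\dot p$ be bounded and continuous in $y$. Let
$\Omega_j(t)\subset B(Ky_j,3t^{1/3})$, $0<t<e^{\vt_j}$, be droplets such that
$\int_{\Gamma_j(t)}|v|$ is uniformly bounded and
$|y_i-y_j|\ge5e^{\min(\vt_i,\vt_j)/3}$ for $i\ne j$. Suppose that, for almost
every $t$,
\begin{align}
\int_{\Gamma_j(t)}\frac{v(x')}{4\pi|x-x'|}\,dS(x')&=f(x,t)-H(x),\qquad x\in\Gamma_j(t),\label{one}\\
K^{-2}e^{2s/3}\Delta_yp(y,s)&=(\psi_\ell*\chi)(Ky,t)-\phi .\label{macro}
\end{align}
Then $\bigcup_j\Omega_j(t)$ is a droplet solution, and $\chi-\phi=\Delta\Psi$
with $|\Psi|\le Ct^{2/3}$.
\end{thm}

\pf Put $\Psi=t^{2/3}p-G_\ell*\chi$. By (\ref{macro}), $\Delta\Psi=\chi-\phi$.
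Hence
$$u:=ct^{-1/3}+\partial_t\Psi=f-G_\ell*(v\,dS)-(\partial_tG_\ell)*\chi$$
satisfies $\Delta u=\partial_t\chi$. Extinctions add no term to $\partial_t\chi$,
since the volumes tend to zero. At time $t$ the droplets have diameter at most
$\ell/2$ and are more than $4\ell$ apart. So on $\Gamma_j(t)$ only droplet $j$
contributes to the convolutions, and it does so at distances where $G_\ell$ is
the Newtonian kernel and $\partial_tG_\ell=0$. Thus (\ref{one}) says that $u=H$.
The bounds on $u$ and $\Psi$ follow from their formulas.\eop

We need two tools. The first describes (\ref{one}) near a sphere. Let
$X^k=B^k_{2,\infty}(S^2)$, with norm
$\|h\|_k=\sup_{i\ge0}2^{ik}\|h^{(i)}\|_{L^2}$. Here $h^{(0)}$ is the component of
$h$ in spherical harmonics of degree $l\le1$, and $h^{(i)}$, $i\ge1$, is the
component of degree $2^i\le l<2^{i+1}$. Let $X^k_\perp$ be the subspace
$h^{(0)}=0$. For small $h\in X^k_\perp$ put
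$$\Phi_h(\omega)=\Bigl(\frac1{4\pi}\int_{S^2}(1+h)^3\Bigr)^{-1/3}(1+h(\omega))\,\omega .$$
The surface $\Phi_h(S^2)$ encloses a domain $D_h$ of volume $4\pi/3$. Let
$\mathbf n_h,H_h,S_h$ be its outer normal, mean curvature and single layer
operator, pulled back to $S^2$. For $q\in\R$, $\xi\in\R^3$ and $h'$ of degree at
least two, define
$$J_h(q,\xi,h')=(q\Phi_h+\xi+D\Phi_h[h'])\cdot\mathbf n_h,\qquad L(h)=J_h^{-1}S_h^{-1}.$$
The following statement is of a standard kind. Its linear part is the
two-phase version of the stability computation of Mullins and Sekerka \cite{ms}.

\begin{thm}\label{shape}
Let $k\in\{6,9\}$. Near $h=0$ in $X^k_\perp$, the function $H_h\in X^{k-2}$ and the
operator $L(h):X^{k-2}\to\R\times\R^3\times X^{k-3}_\perp$ depend analytically on
$h$. For $\alpha\in\R$ and $\xi\in\R^3$,
$$L(h)(\alpha+\xi\cdot\Phi_h-H_h)=(\alpha-1,\ 3\xi,\ -A_\alpha h)+Q_1(h)+\alpha Q_2(h)+Q_3(h)\xi ,$$
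where $Q_1,Q_2$ vanish to second order and $Q_3$ to first order at $0$. On
harmonics of degree $l\ge2$, the operator $A_\alpha$ is multiplication by
$$\tfrac12(2l+1)(l-1)(l+2)-(l-2)(\alpha-1),$$
which is at least $l^3$ when $0\le\alpha\le2$.
\end{thm}

\pf We use the following properties of the spaces $B^r=B^r_{2,\infty}$
\cite{triebel}. On $S^2$ and on the unit ball they are Banach algebras for
$r>3/2$. The trace maps $B^r$ of the ball onto $X^{r-1/2}$, with a bounded right
inverse. The map $u\mapsto(\Delta u,u|_{S^2})$ is an isomorphism from $B^r$ onto
$B^{r-2}\times X^{r-1/2}$ for $r>2$.

The algebra property gives the analyticity of $H_h$ and $J_h$, and
$J_0(q,\xi,h')=q+\xi\cdot\omega+h'$ is invertible. The operator $S_h^{-1}$ is the
sum of the interior and exterior Dirichlet-to-Neumann maps. Extend
$\Phi_h-{\rm id}$ to the ball in $B^{k+1/2}$. The interior problem pulls back to
${\rm div}(a_h\nabla u)=0$, where $a_h\in B^{k-1/2}$ is analytic in $h$ and $a_0=I$.
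A Neumann series shows that its solution operator $X^{k-2}\to B^{k-3/2}$ is
analytic in $h$. So is the normal derivative, with values in $X^{k-3}$. The
Kelvin transform reduces the exterior problem to an interior one for the
radial graph of $1/|\Phi_h|$.

To linearize, let $h$ have degree $l\ge2$. Then $H_h=1+m_lh+O(h^2)$, with
$m_l=(l-1)(l+2)/2$. Put $q=\alpha-1$. The piecewise harmonic function equal to
$H_h$ on the surface and to $\alpha$ at infinity is, to first order,
$$1+m_lr^lh\ \text{ inside},\qquad\alpha-q/r+(m_l-q)r^{-l-1}h\ \text{ outside}.$$
The jump of its normal derivative gives
$S_h^{-1}(\alpha-H_h)=q+((l-1)q-(2l+1)m_l)h+O(h^2)$. Since
$J_h(q,0,h')=q(1+h)+h'$ to first order, we obtain $A_\alpha$. Finally,
$S_0^{-1}(\xi\cdot\omega)=3\xi\cdot\omega$.\eop

The second tool supplies the positions and approximate extinction times. The
group (\ref{group}) acts on pairs $(y,\theta)\in\R^3\times\R$ by the maps
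$(y,\theta)\mapsto(a/K+\lambda Oy,\theta+3\log\lambda)$. They preserve the
hyperbolic metric $e^{-2\theta/3}|dy|^2+d\theta^2$ and the measure
$\Lambda=e^{-\theta}dy\,d\theta$. A Poisson process will not serve, because it has
arbitrarily close pairs and arbitrarily large holes.

\begin{thm}\label{points}
For every $\eta\in(0,1)$ there are numbers $n>0$ and $M\ge10$ with
$nM\ge1/\eta$, and a random set $\Pi=\{(y_j,\theta_j)\}$ with the following
properties. Its law is invariant under the above group and mixing under
translations. Almost surely,
\begin{equation}\label{sep}
|y_i-y_j|\ge10\,e^{\min(\theta_i,\theta_j)/3}\qquad(i\ne j),
\end{equation}
and for all $y\in\R^3$, $s\in\R$ and $\sigma\ge-2$,
\begin{equation}\label{equi}
\Bigl|\frac{\#\{j:|y_j-y|\le Me^{s/3},\ \theta_j>s+\sigma\}}{n\,|B(0,M)|}-e^{-\sigma}\Bigr|\le\eta .
\end{equation}
\end{thm}

\pf Fix $\beta\in(0,1/10)$. Take a Poisson process on $\R^3\times\R$ with arrival
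times in $[0,\infty)$ and intensity $\Lambda$ per unit time. Accept a point if no
previously accepted point lies within distance $\beta$. This is random
sequential adsorption (cf.\ \cite{penrose}). It is well defined, because the
expected number of $k$-step chains of successively earlier neighbours of a
point arriving at time $T$ is at most $(CT)^k/k!$. The Voronoi cells $\mathcal C$
of the accepted points have diameter at most $2\beta$ and contain balls of
radius $\beta/2$. Choose $N$ so that $N\Lambda(\mathcal C)\ge1/\beta$ for all cells.
In each cell put $\lfloor N\Lambda(\mathcal C)\rfloor$ independent $\Lambda$-uniform
points $(y_j^0,\theta_j)$, with independent uniform marks $\omega_j\in S^2$. We
take them to be the first arrivals in the cell of a second, marked, Poisson
process.

Next we separate the points. For small $r$ put $P=\lceil r^{-1/2}\rceil$. Give
point $j$ the candidate positions $y_j^0+3kre^{\theta_j/3}\omega_j$, $0\le k\le P$,
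all within $\beta e^{\theta_j/3}$ of $y_j^0$. Write $j\to i$ if $\theta_i>\theta_j$
and some candidate of $i$ is within $re^{\theta_j/3}$ of some candidate of $j$.
Given the cells, the points are independent and the sum of their laws is at
most $N\Lambda$. So the expected number of $k$-step chains $j\to i\to\cdots$ from a
given point is at most $(N(P+1)^2|B(0,r)|)^k$, which is at most $2^{-k}$ for
small $r$. Hence only finitely many points can be reached from each $j$. We may
therefore define $y_j$ recursively as the first candidate of $j$ at distance
more than $re^{\theta_j/3}$ from all $y_i$ with $j\to i$.

Such a candidate exists. The $y_i$ in question lie within $e^{\theta_j/3}$ of
$y_j^0$. By the separation already achieved, at most one of them has
$\theta_i>\theta_j+3\log(2/r)$. The others lie in $C\log(2/r)$ hyperbolic balls of
radius $2$, each containing at most $CN$ points. Each $y_i$ excludes at most one
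candidate, and $1+CN\log(2/r)\le P$ for small $r$. We thus obtain (\ref{sep})
with $r$ in place of $10$.

Choose $\sigma_1$ with $e^{-\sigma_1}\le\beta\min(1,Nr^3)$. For large $M$,
separation shows that at most $C\beta N|B(0,M)|$ points have
$|y_j-y|\le Me^{s/3}$ and $\theta_j>s+\sigma_1$. To count those with
$s+\sigma<\theta_j\le s+\sigma_1$, note that each point is within distance $3\beta$
of every point of its cell, and that a cell carries between
$(1-\beta)N\Lambda(\mathcal C)$ and $N\Lambda(\mathcal C)$ points. Enlarging and
shrinking the region gives the count
$$N|B(0,M)|\bigl(e^{-\sigma}+O(\beta)+O(e^{\sigma_1/3}/M)\bigr).$$
So (\ref{equi}) holds with $n=N$ if $\beta$ is small, for all large $M$. Finally,
dilate the variable $y$ by $10/r$. This gives (\ref{sep}), with $n=N(r/10)^3$.
The construction is an equivariant function of Poisson processes, so it is
invariant and mixing.\eop

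We can now state the main result.

\begin{thm}\label{main}
Let $c>c_*$ and $\ep_0>0$. There is $\phi_0>0$ such that for every
$\phi\in(0,\phi_0)$ the flow (\ref{MS}) has a scaling state of volume fraction
$\phi$. Its size distribution is within $\ep_0$ of $\nu_c$ in the Wasserstein
distance $W_1$. At all times the boundary of each droplet is, up to
translation and dilation, within $\ep_0$ of the unit sphere in $C^2$.
\end{thm}

The proof uses five lemmas. We choose first a small $\ep>0$, then $n,M,\Pi$ from
Theorem \ref{points} with $\eta=\ep^9$, and then any sufficiently large $K$. From
now on, constants $C$ and those in $O(\cdot)$ depend only on $c$ and $\zeta$.
Constants $C_\ep$ may also depend on $\ep$, but not on $K$, and we take $K$ so
large that every $C_\ep K^{-1/4}$ below is at most $\ep^9$. Until the proof of
the theorem, we fix a realization of $\Pi$ satisfying (\ref{sep}) and
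(\ref{equi}).

For a measurable function $g(y,s)$ of class $C^{10}$ in $y$, define
$$[g](y,s)=\sum_{k=1}^{10}e^{ks/3}\sup_{|y'-y|\le e^{s/3}}|\nabla^kg(y',s)|,$$
$$|g|_\infty=\operatorname*{ess\,sup}|g|,\qquad
|g|_1=\sup_{y,s_0}\int_{s_0}^{s_0+1}|g(y,s)|\,ds,\qquad
\|g\|_\iota=|g|_\iota+K^{1/4}\bigl|[g]\bigr|_\iota\quad(\iota=1,\infty).$$
We use $|\cdot|_\iota$ for functions of $s$ alone as well. We need the integral
norm because the field jumps whenever a droplet vanishes.

We record some facts about (\ref{U}). The function $R$ increases to the
smallest positive root $\rho_c$ of $1-c\rho+\rho^3/3$. We have $\rho_c^2<c$, and
hence $\rho_c^3<3/2$. Fix $\rho_1>\rho_c$ so close to $\rho_c$ that, with
$V_1=\rho_1^3/3$,
$$1+V_1<c\rho_1<3/2,\qquad\lambda_0:=\tfrac12(c\rho_1^{-2}-1)>0 .$$
Define $V_2$ by $c(3V_2)^{1/3}=1/4$. For $\sigma>0$, $U(\sigma)$ is comparable to
$\min(\sigma,1)$, and
\begin{equation}\label{B0}
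U'(\sigma)=\exp\Bigl(-\int_0^\sigma B_0\Bigr),\qquad B_0=cR^{-2}-1\ge\lambda_0 .
\end{equation}
Put $\bar U=\int_0^\infty e^{-\sigma}U\,d\sigma$. Integrating (\ref{U}) against
$e^{-\sigma}$ gives $\int_0^\infty e^{-\sigma}R\,d\sigma=1/c$.

First we rewrite (\ref{one}) for one droplet with anchor $y_0$ and extinction
time $e^\vt$. We seek it in the form
$$Ky_0+t^{1/3}\bigl(b(s)+\rho(s)D_{h(s)}\bigr),\qquad\rho=(3V)^{1/3}.$$
Its volume is $4\pi tV$, and its normal velocity is given by
$$t^{2/3}\rho^2v=J_h\bigl(\dot V+V,\ \rho^2(\dot b+b/3),\ 3V\dot h\bigr).$$
Let $W(z)=w(y_0+K^{-1}e^{s/3}z,s)$ for $|z|\le4$, and let $w_0=W(0)$. The
derivatives of $W$ of orders $1$ to $10$ are bounded by $K^{-1}[w](y_0,s)$.
Taylor's formula gives
$$\rho\bigl(c+W(b+\rho\Phi_h)\bigr)=\alpha+\rho^2\gamma\cdot\Phi_h+Vg_2,$$
where
$$\alpha=\rho(c+W(b)),\qquad\gamma=\nabla W(b),\qquad
g_2=3\int_0^1(1-r)\nabla^2W(b+r\rho\Phi_h)[\Phi_h,\Phi_h]\,dr .$$
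Set
\begin{align*}
\N&=(\N_0,\N_1,\N_2)=Q_1(h)+\alpha Q_2(h)+\rho^2Q_3(h)\gamma+VL(h)g_2,\\
E&=\rho(W(b)-W(0))+\N_0 .
\end{align*}
By Theorem \ref{shape}, equation (\ref{one}) holds if $(V,b,h)$ solves, for
$s<\vt$, the forward-backward system
\begin{equation}\label{FB}
\begin{aligned}
V(s)&=\int_s^\vt\bigl(1+V-(c+w_0)(3V)^{1/3}-E\bigr)\,dr,\\
b(s)&=\int_{-\infty}^se^{-(s-r)/3}\bigl(3\gamma+\rho^{-2}\N_1\bigr)\,dr,\\
h(s)&=\int_{-\infty}^s\exp\Bigl(-\int_r^s\frac{A_\alpha}{3V}\Bigr)\frac{\N_2}{3V}(r)\,dr .
\end{aligned}
\end{equation}
Call a continuous triple with values in $\R\times\R^3\times X^6_\perp$
\emph{admissible} if
$$V(\vt-)=0,\qquad V_2\min(1,\vt-s)\le V\le V_1,\qquad|\dot V|\le2,\qquad
|b|\le1,\qquad\|h\|_9\le\kappa V .$$
We extend $V,\rho,E$ by zero to $s\ge\vt$. If $\chi_0$ is the indicator function
of the droplet, we define a remainder $\mathsf e$ by
\begin{equation}\label{e}
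\frac{K^3}{4\pi}(\psi_\ell*\chi_0)(Ky,t)=V(s)\,\psi\bigl(e^{-s/3}(y-y_0)\bigr)+\mathsf e(y,s).
\end{equation}
It vanishes for $|y-y_0|>2e^{s/3}$. Write $g^*(s)=\sup_y(|g|+[g])(y,s)$.

\begin{lem}\label{drop}
If $\|w\|_\infty\le2\ep^6$, then (\ref{FB}) has a unique admissible solution. It
defines a droplet in $B(Ky_0,3t^{1/3})$ with $\int|v|\,dS\le C$, and
$|E|+\mathsf e^*+\dot{\mathsf e}^*\le C\kappa$. If $w=0$, then $V(s)=U(\vt-s)$.
For two sets of data with the same anchor, and with
$d_0=\|\delta w\|_1+|\delta\vt|$,
$$|\delta V|_\infty+|\delta\dot V|_1\le Cd_0,\qquad|\delta\rho|_1\le C|\delta V|_\infty,\qquad
|\delta E|_1+|(\delta\mathsf e)^*|_\infty+|(\delta\dot{\mathsf e})^*|_1\le C\kappa d_0 .$$
\end{lem}

\pf Consider first a bounded solution of $3V\dot h+A_\alpha h=F_1+3VF_2$, with
$V$ as in the definition of admissibility and $0\le\alpha\le2$. On the $i$th
dyadic block, the propagator from $r$ to $s$ has norm at most $e^{-8^iz}$, where
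$z=\int_r^s(3V)^{-1}$. Therefore
\begin{equation}\label{lin}
\sup_s\|h\|_k\le\sup_s\|F_1\|_{k-3}+C\bigl|\,\|F_2\|_k\bigr|_1 .
\end{equation}
This is maximal regularity in the sense of Da Prato and Grisvard \cite{dg}.
Moreover, $|\dot V|\le2$ gives $V(r)\le V(s)e^{6z}$, and
$(8^i-6)^{-1}\le4\cdot8^{-i}$ for $i\ge1$. So
\begin{equation}\label{lin2}
F_2=0\ \text{ and }\ \|F_1\|_{k-3}\le V\quad\text{imply}\quad\|h\|_k\le4V .
\end{equation}

Given an admissible triple, compute $\alpha,\gamma,\N,E$ from it. Let $b^+,h^+$ be
the last two integrals in (\ref{FB}), and let $V^+$ solve the first equation
with this $E$. We have $0\le\alpha\le2$ and
$\|g_2\|_7\le C\|g_2\|_{H^8}\le C/K$. Theorem \ref{shape} then gives
$\|\N\|_6\le CV/K$ and $|E|\le C/K$. The integrand in the equation for $V^+$ is a
decreasing function of $V^+\in[0,V_1]$. It is at least $1/2$ on $[0,V_2]$,
negative at $V_1$, and at most $2$ in modulus. So $V^+$ exists, is unique and
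satisfies the admissible bounds. Using (\ref{lin2}) for $h^+$, we find
$$|b^+|+|\dot b^+|\le C/K,\qquad\|h^+\|_9\le CV/K\le\kappa V^+,\qquad\|\dot h^+\|_6\le C/K .$$
Thus the new triple is admissible.

Now take admissible triples for two sets of data. On
$s<\vt_-:=\min(\vt,\tilde\vt)$ put
$$D=\sup(|\delta V|+|\delta b|+\|\delta h\|_6),\qquad\rho_*=\max(\rho,\tilde\rho),\qquad
\bar w=(|\delta w|+[\delta w])(y_0,s)\le1 .$$
We have $|\delta\rho|\le3|\delta V|\rho_*^{-2}$, and the integral of $\rho_*^{-2}$
over a unit interval is at most $C$. Also
$|\delta\alpha|\le C(|\delta\rho|+D+\bar w)$. Split $\delta\N=\N'+\N''$ by
changing first $W$ and then the triple. Theorem \ref{shape}, with $k=9$ and
$k=6$ respectively, gives
$$\|\N'\|_6\le CV\bar w/K,\qquad\|\N''\|_3\le C\kappa(\rho_*^2D+|\delta V|).$$
Since $|\N_1|\le C\rho^3/K$, we have
$|\delta(\rho^{-2}\N_1)|\le\rho_*^{-2}|\delta\N_1|+C|\delta\rho|/K$. It follows that
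\begin{equation}\label{dE}
|\delta E|+|\delta(3\gamma+\rho^{-2}\N_1)|\le C\kappa\bigl(D\rho_*^{-2}+\bar w\bigr).
\end{equation}
The difference of the shapes satisfies
$$3V\delta\dot h^++A_\alpha\delta h^+=\N_2'+\N_2''-3\,\delta V\,\partial_s\tilde h^+
-(A_\alpha-A_{\tilde\alpha})\tilde h^+ .$$
The last term is bounded in $X^6$ by $C|\delta\alpha|\tilde V/K\le C(D+V\bar w)/K$.
So (\ref{lin}) and (\ref{dE}) give
$$|\delta b^+|+\|\delta h^+\|_6\le C\kappa(D+\|\delta w\|_1).$$
For the new volumes, dropping the superscript $+$, variation of constants gives
\begin{equation}\label{dV}
\delta V(s)=e^{-\int_s^{\vt_-}B}\,\delta V(\vt_-)
-\int_s^{\vt_-}e^{-\int_s^rB}\bigl(\tilde\rho\,\delta w_0+\delta E\bigr)(r)\,dr,
\end{equation}
where
$$B=\frac{3(c+w_0)}{\rho^2+\rho\tilde\rho+\tilde\rho^2}-1\ge\lambda_0,\qquad
|\delta V(\vt_-)|\le2|\delta\vt| .$$
Altogether $D^+\le C\kappa D+Cd_0$. For fixed data the admissible triples form a
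complete space under $D$, so there is a unique solution. For two solutions we
get $D\le Cd_0$. When $w=0$, the triple $(U(\vt-s),0,0)$ is the solution.

The estimates for $\delta V,\delta\rho,\delta E$ and $\delta\dot V$ on $s<\vt_-$
now follow. The equations also bound $\delta\dot b$ and $\|\delta(V\dot h)\|_3$ by
$Cd_0$ in $|\cdot|_1$. With $z=e^{-s/3}(y-y_0)$ we have
$$\mathsf e=\frac VK\,\mathcal E(z,b,\rho,h),\qquad
\mathcal E=\frac{3K}{4\pi}\int_{D_h}\Bigl(\psi\bigl(z-\tfrac{b+\rho x}K\bigr)-\psi(z)\Bigr)dx .$$
In polar coordinates one sees that $\mathcal E$ is smooth in $z,b,\rho$ and
$h\in C(S^2)$, uniformly in $K$. Since $V\dot\rho=\rho\dot V/3$, the derivative
$K\dot{\mathsf e}$ is linear in $V,\dot V,V\dot b,V\dot h$, with smooth
coefficients. This gives the estimates for $\mathsf e$ on $s<\vt_-$. Finally, the
interval between the two extinction times has length $|\delta\vt|$. On it we use
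$|\dot V|\le2$, $\rho=3V\rho^{-2}$, $\mathsf e^*\le CV/K$ and
$|E|+\dot{\mathsf e}^*\le C/K$ for the surviving droplet.\eop

Next we choose the extinction times. Suppose the field is changed by $w$ and
each logarithmic extinction time $\theta$ by $\tau(\theta)$. Linearizing
(\ref{dV}) suggests that the scaled volume of a droplet with $\theta=s+\sigma$
changes by
\begin{equation}\label{F}
F(s,\sigma)=U'(\sigma)\tau(s+\sigma)-\int_0^\sigma k_\sigma(r)w(s+r)\,dr,\qquad
k_\sigma(r)=R(\sigma-r)\frac{U'(\sigma)}{U'(\sigma-r)} .
\end{equation}
We put $F=0$ for $\sigma\le0$.

\begin{lem}\label{control}
There is a finite signed measure $\mathfrak m$ on $[0,\infty)$, depending only on
$c$, with the following property. Let $p(s)$ be bounded and Lipschitz, and put
$w=\dot p+\frac23p$ and $\tau(s)=\int p(s+r)\,\mathfrak m(dr)$. Then
\begin{equation}\label{cancel}
\int_0^\infty e^{-\sigma}F(s,\sigma)\,d\sigma=p(s)/c .
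\end{equation}
Moreover $|F(s,\sigma)|\le C\sup_{r\ge s}|p(r)|$, and the variation of $F(s,\cdot)$
on any unit interval is at most $C(|p|_\infty+|\dot p|_1)$.
\end{lem}

\pf Put
$$a(r)=\int_r^\infty e^{-\sigma}k_\sigma(r)\,d\sigma
=e^{-r}\int_0^\infty e^{-\sigma}R(\sigma)\frac{U'(\sigma+r)}{U'(\sigma)}\,d\sigma .$$
Then $a(0)=1/c$. By (\ref{B0}), $U'$ is decreasing,
$|U''|\le C(1+\sigma^{-2/3})U'$ and $|U'''|\le C(1+\sigma^{-5/3})U'$. As
$R\le C\sigma^{1/3}$, we get $|a|+|a'|\le Ce^{-r}$ and
$|a''|\le Ce^{-r}(1+r^{-1/3})$. So $a_1=\frac23a-a'$ lies in $W^{1,1}(0,\infty)$.
After an integration by parts, (\ref{cancel}) becomes
$$\int_0^\infty e^{-\sigma}U'(\sigma)\tau(s+\sigma)\,d\sigma=\int_0^\infty a_1(r)p(s+r)\,dr .$$
Apply $1-\partial_s$, which is injective on bounded functions. We obtain the
equivalent equation
$$\tau(s)+\int_0^\infty e^{-\sigma}U''(\sigma)\tau(s+\sigma)\,d\sigma
=a_1(0)p(s)+\int_0^\infty(a_1+a_1')(r)\,p(s+r)\,dr .$$
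Since $\int_0^\infty e^{-\sigma}|U''|<\int_0^\infty|U''|=1$, a Neumann series
gives $\mathfrak m$.

By (\ref{B0}), $k_\sigma(r)$ is decreasing in $r$ and at most $Ce^{-\lambda_0r}$.
Integrating the term $\dot p$ in (\ref{F}) by parts gives the bound on $|F|$.
The bound on the variation follows from $|\dot\tau|_1\le C|\dot p|_1$,
$k_\sigma(\sigma)=0$ and
$|\partial_\sigma k_\sigma(r)|\le C(1+(\sigma-r)^{-2/3})e^{-\lambda_0r}$.\eop

Now define the set and the metric
$$\mathcal S=\{p:\ \|p\|_\infty\le\ep^7,\ \|\dot p\|_\infty\le\ep^6\},\qquad
d(p,\tilde p)=\ep^{-1}\|\delta p\|_\infty+\|\delta\dot p\|_1 .$$
This space is complete, since the bound on $\dot p$ passes to almost everywhere
convergent subsequences. For $p\in\mathcal S$ put
$$\tau(y,s)=\int p(y,s+r)\,\mathfrak m(dr),\qquad\vt_j=\theta_j+\tau(y_j,\theta_j),$$
so that $|\vt_j-\theta_j|\le C\ep^7$. Let $\Omega_j(t)$ be the droplet of Lemma
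\ref{drop} with anchor $y_j$, extinction time $e^{\vt_j}$ and field (\ref{f}).
Write $\sigma_j=\theta_j-s$. For a function $\xi$ on $\R^3$, write
$\xi_j(y,s)=\xi(e^{-s/3}(y-y_j))$. By (\ref{e}),
$$m(y,s):=\frac{K^3}{4\pi n}(\psi_\ell*\chi)(Ky,t)=\frac1n\sum_j(V_j\psi_j+\mathsf e_j).$$
Introduce the screening kernel
$$Y_s(y)=\frac{\mu_s^2e^{-\mu_s|y|}}{4\pi|y|},\qquad\mu_s=\mu e^{-s/3},\qquad
\mu^2=\frac{4\pi n}{cK}.$$
Convolution with $Y_s$ is the operator $(1-\mu_s^{-2}\Delta)^{-1}$. Our map is
\begin{equation}\label{map}
\M(p)=Y_s*Z,\qquad Z=p-c\,(m-\bar U).
\end{equation}
A fixed point satisfies $\Delta p=c\mu_s^2(m-\bar U)$. This is (\ref{macro}) with
\begin{equation}\label{phi}
\phi=4\pi n\bar UK^{-3}.
\end{equation}
We have $\int Y_s=1$, $e^{s/3}\int|\nabla Y_s|=2\mu$ and
$\partial_sY_s=\frac23(Y_s*Y_s-Y_s)$. For $s_1-1\le s\le s_1$ we also have
$Y_s\le2Y_{s_1}$ and $|\nabla Y_s|\le2|\nabla Y_{s_1}|$. Hence, for $\iota=1,\infty$,
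\begin{equation}\label{smooth}
|Y_s*g|_\iota\le2|g|_\iota,\qquad
K^{1/4}\bigl|[Y_s*g]\bigr|_\iota\le C_\ep K^{-1/4}\bigl(|g|_\iota+\bigl|[g]\bigr|_\iota\bigr).
\end{equation}
The second inequality is obtained by putting one derivative on $Y_s$.

The screening length is much larger than the scale on which $\Pi$ is
equidistributed. To use this, define for numbers $q_j$ the local average
$$\av{q_j}(y,s)=\frac1{n|B(0,M)|}\sum_{|y_j-y|\le Me^{s/3},\ \sigma_j>-2}q_j .$$

\begin{lem}\label{average}
(i) If a function $F$ on $(-2,\infty)$ is bounded by $A$ and has variation at
most $A$ on every unit interval, then
$$\av{F(\sigma_j)}=\int_{-2}^\infty F(\sigma)e^{-\sigma}d\sigma+O(\ep^8A).$$
(ii) Let $|\xi|\le C$ be supported in $B(0,2)$, let $|q_j(s)|\le A$, and put
$r=n^{-1}\sum_{\sigma_j>-2}q_j\xi_j$. Then, for $\iota=1,\infty$,
$$\Bigl|Y_s*(gr)-\Bigl(\int\xi\Bigr)\,Y_s*(g\av{q_j})\Bigr|_\iota\le C\ep^9A\|g\|_\iota .$$
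\end{lem}

\pf (i) By (\ref{equi}), the range $\sigma>\log(1/\eta)$ contributes $O(\eta A)$ to
both sides. On the rest, integration by parts and (\ref{equi}) give an error
$O(\eta A\log(1/\eta))$.

(ii) By (\ref{sep}) the supports of the $\xi_j$ are disjoint, so
$|r|\le C_\ep A$. Let $\mathsf A$ denote averaging over balls of radius $Me^{s/3}$.
At most $CM^2$ of the supports meet the boundary of such a ball. Since
$nM\ge\ep^{-9}$, this gives $\mathsf Ar=(\int\xi)\av{q_j}+O(\ep^9A)$. The operator
$\mathsf A$ is symmetric, and
$\|\varphi-\mathsf A\varphi\|_{L^1}\le Me^{s/3}\|\nabla\varphi\|_{L^1}$. Taking
$\varphi=Y_s(y-\cdot)g$, we get
$$|Y_s*(g(r-\mathsf Ar))|\le C_\ep Ae^{s/3}\bigl(|\nabla Y_s|*|g|+Y_s*|\nabla g|\bigr).$$
The norm $|\cdot|_\iota$ of the right side is at most
$C_\ep K^{-1/4}A\|g\|_\iota$.\eop

The next lemma justifies the linearization (\ref{F}).

\begin{lem}\label{response}
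Let $p,\tilde p\in\mathcal S$ and $d=d(p,\tilde p)$. Then, uniformly in $j$, $y$
and $s$,
$$|\delta\vt_j|+|\delta V_j|_\infty\le C\ep d,\qquad
\av{\delta V_j}(y,s)=\delta p(y,s)/c+O(\ep^2d).$$
\end{lem}

\pf Since $\|\delta p\|_\infty\le\ep d$, we have $|\delta\vt_j|\le C\ep d$. Let
$F(y,s,\sigma)$ be the expression (\ref{F}) formed with $\delta p(y,\cdot)$. By
Lemma \ref{control}, $|F|\le C\ep d$. We claim that
\begin{equation}\label{claim}
\delta V_j(s)=F(y_j,s,\sigma_j)+O(\ep^2d)\qquad\text{if }|\sigma_j|\ge\ep^6 .
\end{equation}
If $\sigma_j\le-\ep^6$, both terms vanish. For $\sigma_j\ge\ep^6$ we compare
(\ref{dV}) with (\ref{F}).

Comparison with the data $w=0$, $\vt=\theta_j$ in Lemma \ref{drop} shows that
$V_j(r)$ and $\tilde V_j(r)$ are within $C\ep^6$ of $U(\theta_j-r)$. So both
scaled radii are within $C\ep^2$ of $R(\theta_j-r)$. For
$\sigma=\theta_j-r\ge\ep^6$, all three volumes are comparable to
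$\min(\sigma,1)$, and therefore
$$|B(r)-B_0(\sigma)|\le C\ep^6(1+\sigma^{-5/3}).$$
The integral of $\ep^6\sigma^{-5/3}$ over $\sigma\ge\ep^6$ is $O(\ep^2)$. On the
remaining intervals $(\theta_j-\ep^6,\vt_-)$ and $(\theta_j-\ep^6,\theta_j)$, the
radii and the respective integrals of $B$ and $B_0$ are $O(\ep^2)$.

As $B,B_0\ge\lambda_0$, the kernels multiplying $\delta w(y_j,s+r)$ in
(\ref{dV}) and (\ref{F}), extended by zero, differ by at most
$C\ep^2(1+r)e^{-\lambda_0r}$. Likewise
$e^{-\int_s^{\vt_-}B}=U'(\sigma_j)+O(\ep^2)$. Between the two extinction times
the surviving droplet has $\dot V=-1+O(\ep^2)$, so
$\delta V_j(\vt_-)=(1+O(\ep^2))\delta\vt_j$. The term $\delta E$ contributes
$O(\kappa d)$. This proves (\ref{claim}). For $|\sigma_j|<\ep^6$, formula
(\ref{dV}) and $|\dot V|\le2$ give $|\delta V_j|\le2|\delta\vt_j|+C\ep^2d$. The
first assertion follows.

By (\ref{equi}), the indices with $|\sigma_j|<\ep^6$ have weight $O(\ep^6)$ in
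the average. If $|y_j-y|\le Me^{s/3}$, then Lemma \ref{control}, applied to
$\delta p(y_j,\cdot)-\delta p(y,\cdot)$, gives
$$|F(y_j,s,\sigma)-F(y,s,\sigma)|\le CMK^{-1/4}d .$$
Hence $\av{\delta V_j}=\av{F(y,s,\sigma_j)}+O(\ep^2d)$. Now use Lemma
\ref{average}(i) and (\ref{cancel}).\eop

\begin{lem}\label{contract}
The map $\M$ sends $\mathcal S$ into itself, and
$d(\M(p),\M(\tilde p))\le C\ep\,d(p,\tilde p)$.
\end{lem}

\pf Write $d=d(p,\tilde p)$, and note that $d(p,0)\le2\ep^6$. We have
\begin{equation}\label{dM}
\partial_s\M(p)=\tfrac23\bigl(Y_s*\M(p)-\M(p)\bigr)+Y_s*\dot Z
=Y_s*\bigl(\tfrac23(\M(p)-Z)+\dot Z\bigr).
\end{equation}

\emph{Spatial derivatives.} By (\ref{sep}), during a unit interval of $s$ only
boundedly many droplets contribute to $m$ near a given point. So by Lemma
\ref{drop}, the quantities $|g|_\iota+|[g]|_\iota$ are at most $C_\ep$ for
$g=Z,\dot Z$ with $\iota=\infty$. They are at most $C_\ep d$ for $g=\delta Z$ with
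$\iota=\infty$, and for $g=\delta\dot Z$ with $\iota=1$. By (\ref{smooth}) and
(\ref{dM}), the terms $K^{1/4}[\,\cdot\,]$ in the norms of $\M(p)$ and
$\partial_s\M(p)$ are at most $\ep^9$. For the differences they are at most
$\ep^9d$. It remains to estimate the undifferentiated terms.

\emph{Values.} Lemma \ref{average}(ii) with $g=1$ and Lemma \ref{response} give
$$Y_s*\delta m=Y_s*\delta p/c+O(\ep^2d),$$
where the terms $\delta\mathsf e_j$ contribute at most $C_\ep\kappa d$. The main
term cancels in (\ref{map}). For $p=0$ we have $V_j=U(\sigma_j)$, so
$|\M(0)|_\infty\le C\ep^8$ by Lemma \ref{average}. Hence
\begin{equation}\label{values}
|\delta\M(p)|_\infty\le C\ep^2d,\qquad|\M(p)|_\infty\le C\ep^8 .
\end{equation}

\emph{Time derivative.} Let $I_j$ be the indicator of $s<\vt_j$. Lemma
\ref{response} with $\tilde p=0$ gives $|V_j-U(\sigma_j)|\le C\ep^7$. Therefore
$$|\rho_j-R(\sigma_j)|\le C\ep^7\bigl(\ep^7+U(\sigma_j)\bigr)^{-2/3}\,\mathbf 1_{\{\sigma_j>-C\ep^7\}}.$$
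The right side has bounded variation, and its integral against $e^{-\sigma}$ is
$O(\ep^7)$. By Lemma \ref{average}(i),
\begin{equation}\label{moments}
\av{|\rho_j-R(\sigma_j)|}\le C\ep^7,\qquad\av{\rho_j}=1/c+O(\ep^7),\qquad
\av{I_j}=1+O(\ep^7).
\end{equation}
Put $\hat\psi(z)=-\frac13z\cdot\nabla\psi(z)$, which has integral $1$. By
(\ref{FB}),
\begin{gather*}
\dot m=\frac1n\sum_j\rho_jw(y_j,s)\psi_j+\frac1n\sum_jr_j,\\
r_j=(c\rho_j-I_j)\psi_j+V_j(\hat\psi_j-\psi_j)+E_j\psi_j+\dot{\mathsf e}_j .
\end{gather*}
For any $g$ we have $|g(y_j,s)-g(y,s)|\le[g](y,s)$ on the support of $\psi_j$. So
Lemma \ref{average}(ii) and (\ref{moments}) give
\begin{equation}\label{screen}
\Bigl|Y_s*\Bigl(\frac cn\sum_j\rho_jg(y_j,s)\psi_j-g\Bigr)\Bigr|_\iota\le C\ep^7\|g\|_\iota .
\end{equation}
They also give $|Y_s*n^{-1}\sum_jr_j|_\infty\le C\ep^7$. Take $g=w$ and use
$\dot p-w=-\frac23p$. We obtain $|Y_s*\dot Z|_\infty\le C\ep^7$. By (\ref{dM}) and
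(\ref{values}), $|\partial_s\M(p)|_\infty\le C\ep^7$. Thus $\M(p)\in\mathcal S$ for
small $\ep$.

\emph{Difference of the time derivatives.} We have
$$\delta\dot m=\frac1n\sum_j\rho_j\,\delta w(y_j,s)\psi_j+\frac1n\sum_jr_j',\qquad
r_j'=\delta r_j+\tilde w(y_j,s)\,\delta\rho_j\,\psi_j .$$
By Lemmas \ref{drop} and \ref{response}, the integral of $\sup_y|r_j'|$ over any
interval $[s_1-1,s_1]$ is at most
$$C\bigl(|\delta V_j|_\infty+|\delta\vt_j|+\kappa d\bigr)\le C\ep d .$$
On this interval $r_j'$ vanishes unless $\theta_j>s_1-2$ and
$|y-y_j|\le2e^{s_1/3}$. Since $Y_s\le2Y_{s_1}$, Lemma \ref{average}(ii) at time
$s_1$, with $g=1$ and $\xi=\mathbf 1_{B(0,2)}$, gives
$|Y_s*n^{-1}\sum_jr_j'|_1\le C\ep d$. Together with (\ref{screen}) for $g=\delta w$
and $\iota=1$, this yields
$$|Y_s*\delta\dot Z|_1\le C|\delta p|_\infty+C\ep d\le C\ep d .$$
The Lipschitz bound now follows from (\ref{dM}) and (\ref{values}).\eop

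\noindent{\bf Proof of Theorem \ref{main}:} Fix $\ep$ so small that $\M$ is a
contraction of $\mathcal S$ for all large $K$. Since $n$ does not depend on $K$,
every small $\phi$ has the form (\ref{phi}) for such a $K$. Let $p$ be the fixed
point. Its droplets satisfy (\ref{one}) and (\ref{macro}). The other hypotheses
of Theorem \ref{reduce} follow from Lemma \ref{drop}, (\ref{sep}) and
$|\vt_j-\theta_j|\le1$. So we have a droplet solution.

The solution is a measurable function of $\Pi$, because $p$ and the droplets
are limits of iterations. The norms, the set $\mathcal S$, the admissible triples,
the system (\ref{FB}), the rule defining $\tau$ and the map $\M$ are all
covariant under (\ref{group}). By uniqueness of the fixed points, the solution
is an equivariant function of $\Pi$. It therefore inherits invariance and
mixing from $\Pi$. The potential $\Psi(\cdot,t)$ of Theorem \ref{reduce} is
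stationary and bounded, so $\mathbb E\chi-\phi=\Delta\mathbb E\Psi=0$. We have
obtained a scaling state of volume fraction $\phi$.

Its size distribution exists by the ergodic theorem, and it does not depend on
$t$ by scale invariance. Let $\varphi$ be $1$-Lipschitz with $\varphi(0)=0$. By
(\ref{moments}) and Lemma \ref{average}(i),
$$\av{\varphi(\rho_j)}=\int\varphi\,d\nu_c+O(\ep^7),\qquad\av{I_j}=1+O(\ep^7),$$
uniformly in $y$. Averaging over $y$ shows that the size distribution is within
$C\ep^7$ of $\nu_c$. The statement about shapes follows from
$\|h\|_9\le\kappa$.\eop

We finish with the scaling laws of these states, and with the classical LSW
profile. The variance bound below is a form of the hyperuniformity observed in
coarsening systems; see De Luca, Ma, Nardini and Cates \cite{hyper}.

\begin{thm}\label{last}
(i) For each state constructed above there are constants $N_0,E_0\in(0,\infty)$
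such that, for every $t>0$, the number of droplets and the interfacial area per
unit volume are almost surely $N_0t^{-1}$ and $E_0t^{-1/3}$. Moreover
$\chi(\cdot,t)\to\phi$ in distributions as $t\downarrow0$, and
$${\rm Var}\,|\Omega(t)\cap B(0,L)|\le CL^2t^{4/3}\qquad\text{for all }L>0 .$$
(ii) There are scaling states, one for each small $\phi$, whose size
distributions converge to the classical LSW profile $\nu_{c_*}$ as
$\phi\downarrow0$.\\
(iii) For every integer $k$ and every sufficiently small $\phi$, there are at
least $k$ scaling states of volume fraction $\phi$ with different size
distributions.
\end{thm}

\pf (i) The densities exist and are deterministic by ergodicity. They are
positive and finite by (\ref{moments}), and scale invariance gives the powers of
$t$. The convergence follows from $\chi-\phi=\Delta\Psi$ and
$|\Psi|\le Ct^{2/3}$. Let $\Sigma$ be the spectral measure of
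$\Psi(\cdot,t)-\mathbb E\Psi$, which has mass at most $Ct^{4/3}$. The variance
equals
$$\int|\widehat{\mathbf 1_{B(0,L)}}(\xi)|^2\,|\xi|^4\,\Sigma(d\xi),$$
and $|\widehat{\mathbf 1_{B(0,L)}}(\xi)|\le8\pi L|\xi|^{-2}$.

(ii) Let $c_k\downarrow c_*$. The corresponding solutions of (\ref{U}) converge
pointwise and boundedly, so $\nu_{c_k}\to\nu_{c_*}$. Choose $\phi_k\downarrow0$
below the thresholds of Theorem \ref{main} for $c=c_k$ and $\ep_0=1/k$. For
$\phi_{k+1}\le\phi<\phi_k$, use the state with these parameters.

(iii) The mean of $\nu_c$ is $1/c$. Apply Theorem \ref{main} to $k$ different
values of $c$, with $\ep_0$ less than half the smallest gap between their
reciprocals.\eop

\end{document}
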